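\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\vol}{vol}
\newcommand{\N}{\mathcal N}
\newcommand{\Z}{\mathcal Z}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathbb V}
\newcommand{\M}{\mathbb M}
\newcommand{\F}{\mathbb F}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\bL}{\mathbf L}
\newcommand{\bu}{\mathbf u}
\newcommand{\be}{\mathbf e}
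\newcommand{\bn}{\mathbf n}
\newcommand{\rO}{\mathrm O}

\begin{document}
\title{The arithmetic fundamental lemma for Bessel subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove W.~Zhang's arithmetic fundamental lemma conjecture for the Bessel subgroups of $U(m)\times U(m+2r+1)$ over $\mathbb Q_p$, for all $m\geq1$, all $r\geq0$ and all odd $p$. This includes the conjectured properness of the intersections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an odd prime $p$ and integers $m\geq1$, $r\geq0$, and put $n=m+2r+1$. The arithmetic fundamental lemma (AFL) conjecture for Bessel subgroups, due to W.~Zhang \cite[Conjecture 7.5]{Z22}, predicts that derivatives of certain orbital integrals of Kloosterman type are intersection numbers on the Rapoport--Zink (RZ) space of $U(m)\times U(n)$. The integrals come from Liu's relative trace formula for the Gan--Gross--Prasad conjecture \cite{Liu}. The cycles come from an RZ space whose structure group, the Bessel subgroup, is not reductive. The background is explained in these two articles, and our discussion will be purely local.

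For $r=0$, the conjecture is the AFL of \cite{Z12}, which is now a theorem \cite{Z21,MZ,ZZ1}. Its proofs use Shimura varieties. For $r>0$ the cycles have no global counterpart. We know of no results beyond the special cases in \cite{Z22}, such as orbits for which the problem reduces to $r=0$.

We treat all $m$ and $r$ over the base field $\mathbb Q_p$. The RZ space of the Bessel subgroup is a disjoint union of locally closed formal subschemes of $\N_m\times\N_n$, indexed by lattices $L$. We write $\Z_L$ for their Zariski closures. Here is an informal statement of our results.

\begin{thmA}[Properness, see Theorem \ref{thm:main} (1)]
Let $g$ be a regular element of the non-split unitary group in $n$ variables. Then $\Z_{L_1}\cap(1,g)\Z_{L_2}$ is a proper scheme, and it is empty for all but finitely many $(L_1,L_2)$.
\end{thmA}

Let $\Int(g)$ be the sum of the resulting intersection numbers, weighted by the Bessel character.

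\begin{thmB}[Arithmetic Fundamental Lemma, see Theorem \ref{thm:main} (2)]
If $\gamma$ and $g$ are regular matching elements, then
\[\frac{d}{ds}\Big|_{s=0}\Orb(\gamma,s)=-\Int(g)\log p.\]
\end{thmB}

With the conventions on closures, characters and transfer factors fixed in \S\ref{s:results}, these are the two parts of Zhang's conjecture for $\mathbb Q_p$.

The proof reduces Theorem B to the known semi-Lie AFL in dimension $n$, evaluated at an isotropic vector. A lattice count shows that Liu's integrals arise from the semi-Lie ones by $r$ successive Fourier transforms. On derivatives, each transform produces an extra term. We show that the intersection numbers obey the same recursion, and that the extra term is the contribution of the CM points in the generic fiber.

Fourier transforms were used to compare orbital integrals by Jacquet \cite{J}, W.~Zhang \cite{Z14} and Beuzart-Plessis \cite{BP}. Our geometric step uses the mirabolic divisors of Z.~Zhang \cite{ZZ2}. Its vertical half (Proposition \ref{prop:vertical}) is a non-polarized version of the local modularity of Li--Zhang \cite{LZ}, and is close to Ding's description of principal divisors on moduli of toy shtukas \cite{Ding}. The horizontal half is Proposition \ref{prop:horizontal}. We control the closures by a uniform version of an argument of Tate \cite[\S4.2]{Tate}.

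\section{Statement of Results}\label{s:results}

We recall the groups and orbits of \cite{Liu} in \S\ref{ss:setting} and \S\ref{ss:orbits}. The two sides of the AFL are defined in \S\ref{ss:orb} and \S\ref{ss:int}, and the results are stated in \S\ref{ss:results}.

\subsection{Setting and notation}\label{ss:setting}
Let $F$ be the unramified quadratic extension of $F_0=\mathbb Q_p$, with ring of integers $O$. Fix $\vartheta\in O^\times$ with $\bar\vartheta=-\vartheta$, and give $F^-=\vartheta F_0$ the measure with $\vol(\vartheta\mathbb Z_p)=1$. Put $\eta(x)=(-1)^{v(x)}$, where $v(p)=1$. Let $\psi$ be a character of $F_0$ with kernel $\mathbb Z_p$ and let $\psi_F=\psi\circ\mathrm{tr}$. Hermitian spaces carry the measure that is self-dual for
\[\hat\phi(u)=\int\phi(y)\psi_F((y,u))\,dy.\]
Two lattices have distance $\leq c$ if each contains $p^c$ times the other.

Let $V$ be either the split hermitian space $V^+$ or the non-split space $\V$ of dimension $n$. Fix orthogonal decompositions
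\[V=V_0,\qquad V_{k-1}=(Fe_k\oplus Ff_k)\oplus V_k\quad(1\leq k\leq r),\qquad V_r=Fe_{r+1}\oplus W,\]
with $e_k,f_k$ isotropic and $(e_k,f_k)=(e_{r+1},e_{r+1})=1$. Put $d_k=n-2k$, $G_k=U(V_k)$ and $E_k=\langle e_1,\dots,e_k\rangle$. Let $N_k\subset G_{k-1}$ be the group of elements
\begin{equation}\label{eq:n}
\bn_k(y,z):\quad e_k\mapsto e_k,\quad x\mapsto x-y^*(x)e_k\ \ (x\in V_k),\quad f_k\mapsto f_k+y+\big(z-\tfrac12y^*(y)\big)e_k,
\end{equation}
where $y\in V_k$, $y^*=(\cdot,y)$ and $z\in F^-$. Each $u\in V_k$ defines a character of $U_k=N_1\cdots N_k$,
\[\psi_u\Big(\prod_i\bn_i(y_i,z_i)\Big)=\psi_F\Big(\sum_{i<k}(y_i,e_{i+1})+(y_k,u)\Big).\]

Decompose $V'=F_0^n$ in the same way along its standard basis, with pieces $V'_k$ and $W'$. Put $S_k=\{\gamma\in GL(V'_k\otimes F)\mid\gamma\bar\gamma=1\}$ and $\mathbf V_k=V'_k\times(V'_k)^*$. Let $\be_k\in\mathbf V_{k-1}$ consist of $e_k$ and the coordinate function of $f_k$, where $f_{r+1}:=e_{r+1}$. Formula \eqref{eq:n} with independent $y,y^*,z$ defines elements $\bn'_k(y,y^*,z)$ of an algebraic group $N'_k$. For $\bu=(u_1,u_2)\in\mathbf V_k$, put
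\[\psi'_\bu(\bn'_k(y,y^*,z))=\psi_F\big(-\vartheta^{-1}u_2(y)-\vartheta\,y^*(u_1)\big).\]
This character of $N'_k(F)$ is trivial on $N'_k(F_0)$. We extend it to $U'_k(F)=N'_1(F)\cdots N'_k(F)$ by $\psi'_{\be_{i+1}}$ on $N'_i(F)$ for $i<k$.

\subsection{Regular orbits}\label{ss:orbits}
Fix $a_1,\dots,a_r\in F^\times$. Let $w_k$ send $e_k$ to $a_kf_k$ and $f_k$ to $\bar a_k^{-1}e_k$, and fix the other summands. For $g$ in $G_k$ or $S_k$, write $g^\sharp=w_1\cdots w_kg$.

A pair $(g,u)\in G_k\times V_k$ is \emph{regular} if $u$ is cyclic for $g$. A pair $(\gamma,\bu)\in S_k\times\mathbf V_k$ is regular if $u_1$ and $u_2$ are cyclic. We call $k$ the \emph{level}. A regular pair is \emph{strongly regular} if its characteristic polynomial is separable. Two regular pairs \emph{match} if their characteristic polynomials agree and $u_2(\gamma^ju_1)=(g^ju,u)$ for all $j$. Each regular $(\gamma,\bu)$ matches one orbit, for exactly one of $V^+$ and $\V$. Its transfer factor is
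\[\omega(\gamma,\bu)=\eta(a_1\cdots a_k)^{n-1}\,\eta\big(\det(u_1,\gamma u_1,\dots,\gamma^{d_k-1}u_1)\big).\]
We apply these notions to $g\in G_r$ and $\gamma\in S_r$ by taking $u=e_{r+1}$ and $\bu=\be_{r+1}$. As the $a_i$ vary, the corresponding $g^\sharp$ and $\gamma^\sharp$ represent the regular orbits of \cite{Liu}.

\subsection{Orbital integrals}\label{ss:orb}
For regular $\gamma\in S_r$, put
\[\Orb(\gamma^\sharp,s)=\omega(\gamma,\be_{r+1})\int_{GL(W')}\int_{U'_r(F)}1_{GL_n(O)}(h^{-1}x^{-1}\gamma^\sharp\bar xh)\,\psi'_{\be_{r+1}}(x)\,\eta(\det h)|\det h|^s\,dx\,dh.\]
The integral points of both groups have volume $1$.

\subsection{Intersection numbers}\label{ss:int}
Let $\F=\overline{\mathbb F}_p$ and $\breve O=W(\F)$, and fix $O\to\breve O$. Let $\N_d$ be the RZ space of principally polarized $p$-divisible groups $X$ with $O$-action of signature $(d-1,1)$ and a polarized quasi-isogeny to the supersingular framing object $\mathbb X_d$ \cite{KR}. It is formally smooth of relative dimension $d-1$ over $\breve O$. Let $\E/\breve O$ be the group of signature $(1,0)$, with special fiber $\mathbb E$. Identify $\Hom^0_O(\mathbb E,\mathbb X_{d_k})$ with $\V_k$. The locus $\Z(u)\subset\N_{d_k}$ where $u\neq0$ lifts to a homomorphism is a relative Cartier divisor, and $\N_m=\Z(e_{r+1})\subset\N_{m+1}$.

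Let $\mathcal L$ be the set of lattices $L=x(Oe_1+\dots+Oe_{r+1})$ with $x\in U_r$, and put $\theta(L)=\psi_{e_{r+1}}(x)$. Let $\Z(L)^\dagger\subset\N_n$ be the locus where $L$ lifts to a closed immersion $L\otimes_O\E\to X$. It is formally smooth by Grothendieck--Messing theory. The orthogonal complement of $L\otimes\E$, modulo $(L\cap E_r)\otimes\E$, defines a map $\Z(L)^\dagger\to\N_m$. The graphs of these maps make up the RZ space of the Bessel subgroup \cite{Z22}.

\begin{defn}
Let $\Z_L\subset\N_m\times\N_n$ be the smallest closed formal subscheme containing this graph (see Proposition \ref{prop:closure}). For regular $g\in U(\V_r)$, put
\[\Int(g^\sharp)=\sum_{L_1,L_2\in\mathcal L}\theta(L_1)^{-1}\theta(L_2)\,\chi\big(\N_m\times\N_n,\ \mathcal O_{\Z_{L_1}}\otimes^{\mathbb L}\mathcal O_{(1,g^\sharp)\Z_{L_2}}\big).\]
\end{defn}

\subsection{FL and AFL}\label{ss:results}
We first state our main input. For $\Lambda=hO^n$, put $v(\Lambda)=v(\det h)$. For pairs of level $0$, put
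\[\rO'_0(\gamma,\bu,s)=\omega(\gamma,\bu)\sum_\Lambda(-p^{-s})^{v(\Lambda)},\]
summed over the lattices $\Lambda=\bar\Lambda=\gamma\Lambda$ with $u_1\in\Lambda$ and $u_2(\Lambda)\subset O$. For $V^+$, let $\rO_0(g,u)$ be the number of self-dual lattices $\Lambda=g\Lambda$ that contain $u$. For $\V$, put
\[\Gamma_g=\{(x_1,x_2)\mid x_1=gx_2\}\subset\N_n\times\N_n,\qquad\Int_0(g,u)=\chi(\mathcal O_{\Z(u)}\otimes^{\mathbb L}\mathcal O_{\Gamma_g}),\]
where $\Z(u)$ is embedded diagonally.

\begin{thm}[Semi-Lie FL and AFL, \cite{BP,Z21,ZZ1}]\label{thm:input}
Let $(\gamma,\bu)$ and $(g,u)$ be strongly regular matching pairs of level $0$. If $V=V^+$, then $\rO'_0(\gamma,\bu,0)=\rO_0(g,u)$. If $V=\V$, then $\rO'_0(\gamma,\bu,s)$ vanishes at $s=0$ with derivative $-\Int_0(g,u)\log p$.
\end{thm}

\begin{thm}\label{thm:main}
Let $g\in U(\V_r)$ be regular.
\begin{enumerate}
\item The intersections $\Z_{L_1}\cap(1,g^\sharp)\Z_{L_2}$ are proper schemes, and only finitely many are non-empty.
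\item If $\gamma\in S_r$ matches $g$, then $\Orb(\gamma^\sharp,s)$ vanishes at $s=0$ with derivative $-\Int(g^\sharp)\log p$.
\end{enumerate}
\end{thm}

We will define $\rO'_k$, $\rO_k$ and $\Int_k$ for all levels $k\leq r$. Proposition \ref{prop:FL} gives the recursion for the derivatives, and Theorem \ref{thm:levelk} compares it with the one for $\Int_k$.

\section{Fundamental Lemma}

\subsection{Fourier transforms of orbital integrals}\label{ss:hankel}
Let $K_0=\prod K_{0,i}$ be an \'etale $F_0$-algebra. Put $K=K_0\otimes F=\prod K_i$, $\psi_0=\psi\circ\mathrm{tr}_{K_0/F_0}$ and $\chi_s(b)=(-p^{-s})^{v(Nb)}$. Give $K_0$ the self-dual measure. For $\xi,\xi'\in K_0^\times$, put
\[J_s(\xi,\xi')=\int_{K_0^\times}\psi_0(b\xi+b^{-1}\xi')\chi_s(b)\,|Nb|^{-1}db.\]
In each factor, this is a sum over the shells on which the normalized valuation $v_i(b)$ is constant. Let $\mathfrak d_i$ generate the different of $K_{0,i}$. A shell contributes zero if $v_i(b\xi)\neq v_i(\xi'/b)$ and one of them is less than $-v_i(\mathfrak d_i)-1$. So the sum is finite.

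Call $i$ \emph{inert} if $K_i$ is a field. Let $\mathsf e_i$ and $\mathsf f_i$ be the ramification and residue degrees of $K_{0,i}$, and put $q_i=p^{\mathsf f_i}$.

Let $M=\bigoplus M_i$ be a free $K$-module of rank one with a non-degenerate hermitian form $\langle\ ,\ \rangle$, and put $(\ ,\ )=\mathrm{tr}_{K/F}\langle\ ,\ \rangle$. Write $x=(x_i,x^i)$ with $x_i\in M_i$. For inert $i$, put $\lev(x_i)=v_i(\mathfrak d_i\langle x_i,x_i\rangle)$, so that $\vol(O_{K_i}x_i)=q_i^{-\lev(x_i)}$. The sign $\varepsilon(M)=\prod_{i\text{ inert}}(-1)^{\lev(x_i)}$ is $1$ exactly when $M$ is split over $F$. Let $M^{(i)}$ be obtained by replacing $M_i$ with the other hermitian $K_i$-line. For $\phi\in C_c^\infty(M^{(i)})$ and a generator $u$ of $M$, put
\[\mathcal A_i\phi(u)=\int_{M^{(i)}}\phi(t)\,\kappa_i\big(\lev(u_i)+\lev(t_i)\big)\,\psi_F((t^i,u^i))\,dt,\]
where $\kappa_i(\nu)=\frac{\nu+1}2+\frac1{q_i+1}$ for $\nu\geq-1$ and $\kappa_i(\nu)=0$ otherwise.

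Let $T\subset K^\times$ be the group of elements of norm one. Put $\phi^T(u)=\int_T\phi(tu)\,dt$, taken as a limit over products of annuli if necessary. We view $T$-invariant functions on the generators of $M$ as functions of $\xi=\langle u,u\rangle$, extended by zero to $K_0^\times$. For such a function $\Phi$, put
\[\mathcal F\Phi(\xi)=\varepsilon(M)\int J_0(\xi,\xi')\Phi(\xi')\,d\xi'.\]

\begin{lem}\label{lem:hankel}
\begin{enumerate}
\item For $\phi\in C_c^\infty(K_0\times K_0)$, put $\phi^s(\xi)=\int\phi(b^{-1},b\xi)\chi_s(b)\,d^\times b$, and form $\hat\phi$ with the kernel $\psi_0(u_2y_1+u_1y_2)$. Then $\hat\phi^s(\xi)=\int J_s(\xi,\xi')\phi^s(\xi')\,d\xi'$, with absolute and uniform convergence near $s=0$.
\item If $\phi$ is compactly supported and square integrable on $M$, then $(\hat\phi)^T=\mathcal F(\phi^T)$. Moreover, $J_0(\xi,\xi')=0$ unless $\xi$ and $\xi'$ are represented by the same $M$.
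\item Let $M$ be non-split, let $\xi=\langle u,u\rangle$ with $u\in M$, and let $\phi\in C_c^\infty(M')$ with $M'$ split. Then
\[\int\partial_sJ_s(\xi,\xi')|_{s=0}\,\phi^T(\xi')\,d\xi'=\begin{cases}-\mathsf f_i\log p\cdot(\mathcal A_i\phi)^T(u)&\text{if }M'=M^{(i)},\\0&\text{if there is no such }i.\end{cases}\]
\end{enumerate}
\end{lem}

By (3), we may write $\mathcal A_i(\phi^T)$ for $(\mathcal A_i\phi)^T$.

\begin{proof}
In (1), truncate the integral over $b$, insert the definition of $\hat\phi$, and substitute $(y_1,y_2)=(b'^{-1},b'\xi')$. By the remark on shells, the truncated integrals over $b$ are bounded on the support of $\phi$ by a multiple of $\prod_i(1+|v_i(y_1y_2)|)\,|y_1y_2|_i^{-|\mathrm{Re}\,s|}$. Dominated convergence proves (1). The same bound reduces (2) and (3) to a computation of kernels in each factor. The split factors are covered by (1). So let $i$ be inert, and drop it from the notation.

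Let $j(\xi')d\xi'$ be the image of the measure $\psi_F((y,u))dy$ under $y\mapsto\langle y,y\rangle$. Its Fourier transform is the Gauss integral
\[\int_M\psi_0(b\langle y,y\rangle)\psi_F((y,u))\,dy=(-1)^{\lev(u)}\chi_0(b)|Nb|^{-1}\psi_0(-\xi/b).\]
Inversion gives $j(\xi')=(-1)^{\lev(u)}J_0(\xi,\xi')$, which proves (2).

In (3), the modules $M$ and $M'$ differ in an odd number of factors, and $J_0$ vanishes in each of these. So only $M'=M^{(i)}$ can contribute. In the factor $i$, write $\xi'=\langle t,t\rangle$. Then $\nu=\lev(u)+\lev(t)$ is odd. With $X=-q^{-s}$, summation over the shells gives
\[J_s(\xi,\xi')=\chi_s(\mathfrak d\xi)^{-1}|N\mathfrak d|^{1/2}\Big((1-q^{-1})\sum_{j=0}^\nu X^j-q^{-1}(X^{-1}+X^{\nu+1})\Big)\]
for $\nu\geq-1$, and zero otherwise. The derivative at $s=0$ is
\[(-1)^{\lev(u)}|N\mathfrak d|^{1/2}(1+q^{-1})\,\kappa(\nu)\log q.\]
The image of $dt$ is $|N\mathfrak d|^{1/2}(1+q^{-1})d\xi'$, and the signs from all factors multiply to $\varepsilon(M)=-1$.
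\end{proof}

We apply this to $K=F[g]$ and $M=V_k$, for $g\in G_k$ with separable characteristic polynomial. Here $K_0$ is the algebra of self-adjoint elements and $T$ is the centralizer of $g$. For a function $\Phi$ on pairs of level $k-1$, put
\[\Phi^\flat(g,y)=\int_{F^-}\Phi\big(w_k\,g\,\bn_k(y,z),\,e_k\big)\,dz,\qquad(g,y)\in G_k\times V_k.\]
The operators $\mathcal F$ and $\mathcal A_i$ act in the variable $y$.

\subsection{Orbital integrals on unitary groups}\label{ss:unitary}
Let $1\leq k\leq r$. Every lattice in $E_k$ has the form $L=x\bigoplus_ip^{-\lambda_i}Oe_i$ with $x$ upper triangular unipotent. A pair $\bL=(L_1,L_2)$ is \emph{relevant} if both lattices have the same exponents and $0\leq\lambda_1\leq\dots\leq\lambda_k$. Then $\theta(L)=\psi_F(-\sum_i x_{i,i+1})$ is well-defined for both. We put
\[b(\bL)=\theta(L_1)^{-1}\theta(L_2)\prod_{i\leq k}p^{2\lambda_i(d_i+1)},\qquad\lambda=\lambda_k,\quad e=p^{-\lambda}e_k,\quad f=p^\lambda f_k,\quad d=d_k.\]
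For a lattice $\Lambda$, put $\Lambda^{(k)}=(\Lambda\cap E_k^\perp)/(\Lambda\cap E_k)$.

Let $V=V^+$ and $g\in G_k$. Let $\mathcal C(g)$ be the set of pairs of self-dual lattices $\Lambda_1=g^\sharp\Lambda_2$ such that $\bL=(\Lambda_1\cap E_k,\Lambda_2\cap E_k)$ is relevant and $\Lambda_1^{(k)}=\Lambda_2^{(k)}=:\Lambda'$. Write $\Lambda_j^{(k-1)}/Oe=\Lambda'+O(f+\delta_j)$, and put $\delta=\delta_2-\delta_1\in V_k/\Lambda'$. Define
\begin{equation}\label{eq:Ok}
\rO_k(g,u)=\sum_{\mathcal C(g)}b(\bL)\,1_{\Lambda'}(p^{-\lambda}u)\,\psi_F((\delta,p^{-\lambda}u)).
\end{equation}
If $u\in\Lambda'$, then $u+c_je\in\Lambda_j^{(k-1)}$ exactly for $c_j\equiv-(u,\delta_j)$ modulo $O$. Thus $\psi_F((\delta,u))=\psi_F(c_1-c_2)$.

\begin{lem}\label{lem:bounded}
Consider the integral lattices $\Lambda$ in $V^+$ or $\V$ that contain $L_1+w_1\cdots w_kL_2$ for a relevant pair $\bL$. Only finitely many $\bL$ occur, and $\Lambda$ has bounded distance from $\bigoplus_{i\leq k}(Oe_i\oplus Of_i)\oplus(\Lambda\cap V_k)$.
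\end{lem}

\begin{proof}
The pairing between $L_1$ and $w_1\cdots w_kL_2$ has an integral matrix ${}^t\bar x_1\,\mathrm{diag}(p^{-2\lambda_i}a_i)\,x_2$ with $x_j$ upper triangular unipotent. Its determinant bounds the $\lambda_i$. The entries of $x_j$ are quotients of its minors by its leading principal minors, so they are bounded as well. Hence $\Lambda$ contains a fixed lattice of $V_k^\perp$. Its projection to $V_k^\perp$ lies in the dual of that lattice.
\end{proof}

It follows that $g$ moves the lattices $\Lambda'$ in \eqref{eq:Ok} by a bounded distance. If $g$ has separable characteristic polynomial, its conjugacy class is closed, so $\mathcal C(g)$ is finite modulo $T$.

\begin{lem}\label{lem:unitary}
For strongly regular $(g,y)$, we have
\begin{equation}\label{eq:Oflat}
\rO_{k-1}^\flat(g,y)=\sum_{\mathcal C(g)}b(\bL)\,p^{-2\lambda d}\,1_{\delta+\Lambda'}(p^\lambda y).
\end{equation}
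Consequently $\rO_k=\mathcal F\rO^\flat_{k-1}$.
\end{lem}

\begin{proof}
Consider $\rO_{k-1}(\cdot,e_k)$. The characteristic function in \eqref{eq:Ok} imposes $\lambda_k\geq\lambda_{k-1}$, where $\lambda_0=0$. The character supplies the last factor of $\theta(L_1)^{-1}\theta(L_2)$. So the terms are the pairs with $\Lambda_1^{(k-1)}=\Lambda_2^{(k-1)}$ that cut out a relevant pair $\bL$ in $E_k$, with weight $b(\bL)p^{-2\lambda(d+1)}$.

Now replace $\Lambda_2$ by $\bn_k(y,z)\Lambda_2$. This changes neither $\bL$ nor $\Lambda_2^{(k)}$. The terms for $w_kg\bn_k(y,z)$ become the elements of $\mathcal C(g)$ with $\bn_k(y,z)\Lambda_1^{(k-1)}=\Lambda_2^{(k-1)}$. This holds exactly when $p^\lambda y\in\delta+\Lambda'$ and $z$ lies in a certain coset of $p^{-2\lambda}\vartheta\mathbb Z_p$. We obtain \eqref{eq:Oflat}. Its termwise Fourier transform is \eqref{eq:Ok}.
\end{proof}

\subsection{Orbital integrals on $S_k$}
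Let $\Lambda\subset F^n$ be a lattice. Put $b'_0(\Lambda,\bu)=1$ if $\Lambda=\bar\Lambda$, $u_1\in\Lambda$ and $u_2(\Lambda)\subset O$, and put $b'_0(\Lambda,\bu)=0$ otherwise. Define
\begin{align}
b'_k(\Lambda,\bu)&=\int_{N'_k(F)/N'_k(F_0)}b'_{k-1}(x^{-1}\Lambda,\be_k)\,\psi'_\bu(x)\,dx,\label{eq:bk}\\
\rO'_k(\gamma,\bu,s)&=\omega(\gamma,\bu)\sum_{\Lambda=\gamma^\sharp\bar\Lambda}(-p^{-s})^{v(\Lambda)}\,b'_k(\Lambda,\bu).\label{eq:Oprime}
\end{align}
Let $p^{-\lambda_i}Oe_i$, $\Lambda^{(k)}$ and $p^{\mu_i}Of_i$ be the graded pieces of $\Lambda$ for the flag stabilized by $U'_k$. The function $b'_k(\cdot,\bu)$ transforms by $\psi'_\bu$ under $U'_k(F)$. It can therefore be non-zero only if $\psi'_\bu$ is trivial on the stabilizer of $\Lambda$. Translate $\Lambda$ to the direct sum of its graded pieces. Induction on $k$ then shows that $b'_k(\Lambda,\bu)\neq0$ implies
\begin{gather*}
\Lambda^{(k)}=\bar\Lambda^{(k)},\qquad0\leq\lambda_1\leq\dots\leq\lambda_k,\qquad0\leq\mu_1\leq\dots\leq\mu_k,\\
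u_1\in p^{\lambda_k}\Lambda^{(k)},\qquad u_2(\Lambda^{(k)})\subset p^{\mu_k}O.
\end{gather*}
The first of these conditions, in level $k-1$, shows that the integrand in \eqref{eq:bk} has compact support.

For $k=r$ and $\bu=\be_{r+1}$, all $\lambda_i$ and $\mu_i$ must vanish. Then $\Lambda=xhO^n$ with $x\in U'_r(F)$ and $h\in GL(W')$, and $b'_r(\Lambda,\be_{r+1})=\psi'_{\be_{r+1}}(x)$. Hence
\begin{equation}\label{eq:Liu}
\rO'_r(\gamma,\be_{r+1},s)=\Orb(\gamma^\sharp,s).
\end{equation}

For $\mathbf y=(y_1,y_2)\in\mathbf V_k$ and $z\in F^-$, put $x(\mathbf y,z)=\bn'_k(-\vartheta y_1/2,\,-y_2/(2\vartheta),\,-z/2)$. These elements represent $N'_k(F)/N'_k(F_0)$, with measure $d\mathbf y\,dz$, and
\[\psi'_\bu(x(\mathbf y,z))=\psi(u_2(y_1)+y_2(u_1)).\]

\begin{lem}\label{lem:match}
Let $(\gamma,\mathbf y)$ and $(g,y)$ be strongly regular matching pairs of level $k$, and put $x=x(\mathbf y,z)$. Then $(x^{-1}w_k\gamma\bar x,\be_k)$ is regular, has transfer factor $\omega(\gamma,\mathbf y)$, and matches $(w_kg\bn_k(y,z),e_k)$. It is strongly regular for all but finitely many $z$.
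\end{lem}

\begin{proof}
We have $\bar x=x^{-1}$. So conjugation by $x$, which fixes $\be_k$, takes $x^{-1}w_k\gamma\bar x$ to $w_k\gamma\bn'_k(\vartheta y_1,\vartheta^{-1}y_2,z)$. Thus both elements have the shape $g_1=w_kg\bn$ with $\bn$ as in \eqref{eq:n}. Put
\[\rho(t)=t^2+a_kt\Big(y^*\big((t-g)^{-1}gy\big)+\tfrac12y^*(y)-z\Big)-a_k/\bar a_k.\]
Block elimination gives $\det(t-g_1)=\rho(t)\det(t-g)$. It also shows that the $f_k$-coordinate of $(t-g_1)^{-1}e_k$ is $a_k/\rho(t)$. So the invariants agree. As $z$ varies, $\det(t-g_1)$ moves in a pencil without base points, whose general member is separable.

Finally, $g_1e_k=a_kf_k$, and $g_1^{j+1}e_k\equiv a_kg^jy$ for $j\geq1$ modulo the span of the preceding vectors. This gives regularity and the transfer factor.
\end{proof}

\subsection{Values and derivatives}
For a strongly regular pair $(g,u)$ for $\V$ and a matching $(\gamma,\bu)$, put
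\[D_k(g,u)=-(\log p)^{-1}\,\partial_s\rO'_k(\gamma,\bu,s)|_{s=0}.\]

\begin{prop}\label{prop:FL}
Let $(\gamma,\bu)$ and $(g,u)$ be strongly regular matching pairs of level $k\geq1$. Then $\rO'_k(\gamma,\bu,0)$ equals $\rO_k(g,u)$ if $V=V^+$, and vanishes if $V=\V$. In the second case,
\begin{equation}\label{eq:recursion}
D_k+\mathcal FD_{k-1}^\flat=\sum_{i\text{ inert}}\mathsf f_i\,\mathcal A_i\rO^\flat_{k-1},
\end{equation}
where the $i$-th term is formed with the action of $g$ on $V_k^+\cong\V_k^{(i)}$.
\end{prop}

\begin{proof}
Put $\phi_\Lambda(\mathbf y)=\int b'_{k-1}(x(\mathbf y,z)^{-1}\Lambda,\be_k)\,dz$. Then $b'_k(\Lambda,\cdot)=\hat\phi_\Lambda$, and Lemma \ref{lem:match} gives
\[\int\rO'_{k-1}(x^{-1}w_k\gamma\bar x,\be_k,s)\,dz=\omega(\gamma,\mathbf y)\sum_{\Lambda=\gamma^\sharp\bar\Lambda}(-p^{-s})^{v(\Lambda)}\phi_\Lambda(\mathbf y).\]
The $\Lambda$ with $\phi_\Lambda\neq0$ are finite in number modulo $K_0^\times$. Indeed, their $\lambda_i$ and $\mu_i$ are non-negative and $\Lambda^{(k)}=\bar\Lambda^{(k)}$. So the argument for $\mathcal C(g)$ applies, with the pairing between $\Lambda$ and its dual in place of the hermitian form.

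Identify $\mathbf V_k$ with $K_0\times K_0$ by means of $u_1$ and the trace. By Lemma \ref{lem:hankel} (1), the function $\rO'_k(\gamma,\cdot,s)$ is the transform of the last display by the kernel $J_s$. We argue by induction, starting from Theorem \ref{thm:input}. By Lemma \ref{lem:match}, the display has value $\rO_{k-1}^\flat$ at $s=0$ on split modules. On non-split modules it has value $0$ and derivative $-D_{k-1}^\flat\log p$. Lemmas \ref{lem:hankel} (2) and \ref{lem:unitary} now give the values. The product rule and Lemma \ref{lem:hankel} (3) give \eqref{eq:recursion}.
\end{proof}

\section{Fourier Transforms of Special Divisors}

\subsection{Recollections}\label{ss:facts}
We use the following facts on $\N_d$ from \cite{RZ,VW,KR,SW}. Let $\M=\Hom_O^0(\mathbb E,\mathbb X_d)$, and let $\Lie(X)_1$ be the eigenspace of rank one in $\Lie(X)$.

A point $x\in\N_d(O_{\Cp})$ has a self-dual \emph{Tate lattice} $\Lambda_x=\Hom_O(T\E,TX)$ and a \emph{period} $\ell_x:\M\to\Lie(X)_1[1/p]$. The kernel of $\ell_x$ consists of the vectors that lift up to a power of $p$. It embeds isometrically in $\Lambda_x[1/p]$. The period map to projective space is an \'etale covering of the admissible locus, whose classical points are the weakly admissible ones. Its fiber through $x$ is the set of self-dual lattices in $\Lambda_x[1/p]$.

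For $x\in\N_d(\F)$, the lattice $\Xi_x=\Hom_O(\mathbb E,X)$ satisfies $\Xi_x\subset\Xi_x^\vee\subset p^{-1}\Xi_x$. It determines the Dieudonn\'e lattice up to bounded distance. The points where $\Xi_x$ contains a given lattice form a projective scheme. The reduced locus $\N_{d,\mathrm{red}}$ has dimension $\lfloor(d-1)/2\rfloor$, and it cuts out the supersingular locus in the spectrum of each complete local ring. For odd $d$, its components $\mathcal V(\Xi)$ are indexed by the \emph{modular} lattices $\Xi=p\Xi^\vee$, and $\mathcal V(\Xi)\subset\Z(u)$ if and only if $u\in\Xi$. For even $d$, there are no modular lattices in $\M$.

Let $\N_d^{GL}$ be the RZ space without polarization, with framings of height zero. The loci $\Z(y)$ and $\Z^*(u)$ where $y:\mathbb E\to\mathbb X_d$ and $(\cdot,u):\mathbb X_d\to\mathbb E$ lift are Cartier divisors for $y,u\neq0$ \cite[\S2]{ZZ2}. Both kinds restrict to the usual divisors on $\N_d$.

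\subsection{Vertical curves}

\begin{prop}\label{prop:vertical}
Let $C\to\N_d^{GL}$ be a map from a smooth projective connected curve over $\F$. Then $\phi(y)=\deg_C\Z(y)$ and $\phi^*(u)=\deg_C\Z^*(u)$ extend to Schwartz functions on $\M$, and $\hat\phi=-\phi^*$.
\end{prop}

\begin{proof}
\emph{Step 1: Lattices.} Put $Q=p^2$. Over the perfection of $C$, let $\mathbf D_0\oplus\mathbf D_1$ be the covariant Dieudonn\'e module, with operators $\mathsf F$ and $\mathsf V$. Then $A=\mathbf D_0$ and $B=\mathsf V^{-1}\mathbf D_1$ are families of Witt vector lattices in $\M$. The operator $\tau=\mathsf V^{-1}\mathsf F$ is the $Q$-Frobenius fixing $\M$. Both $A$ and $\tau A$ have colength one in $B$.

Let $\Lambda^-\subset\M$ be the largest lattice contained in $A$, and let $\Lambda^+\subset\M$ be the smallest one whose span contains $B$. We claim that $p\Lambda^+\subset\Lambda^-$. This can be checked at the generic point, and it is clear if $A=\tau A$. Otherwise put $A^j=A+\dots+\tau^jA$, and let $l$ be minimal with $A^l=\tau A^l$. Then $A^l$ is the span of $\Lambda^+$, and $p\Lambda^+\subset A^{l-1}$. We have $A^j\cap\tau A^j=\tau A^{j-1}$ for $0<j<l$. So descending induction gives $p\Lambda^+\subset A$.

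Thus $U=\Lambda^+/\Lambda^-$ is an $\mathbb F_Q$-vector space. We get subbundles $\bar A\subset\bar B\supset\tau\bar A$ of $U\otimes\mathcal O$. Let $a$ be the rank of $\bar A$. As the framing has height zero, $\vol(\Lambda^-)=p^{-1}Q^{-a}$. Put $\alpha=\deg\bar A$ and $\beta=\deg(\bar B/\tau\bar A)$.

\emph{Step 2: Multiplicities.} Put $\Phi=p\phi$ and $\Phi^*=p^2\phi^*$. We claim that these are functions on $U$ and on $U^*=(\Lambda^-)^\vee/(\Lambda^+)^\vee$, extended by zero, with
\begin{equation}\label{eq:mult}
\begin{aligned}
\Phi(0)&=\deg(\bar B/\bar A)=\beta+(Q-1)\alpha,&\qquad\Phi(y)&=\textstyle\sum_Pv_P(y\bmod\bar A)\quad(y\neq0),\\
\Phi^*(0)&=-\beta,&\Phi^*(u)&=\textstyle\sum_Pv_P(u|_{\bar B})\quad(u\neq0).
\end{aligned}
\end{equation}
By Grothendieck--Messing theory, the normal bundles of $\Z(y)$ and $\Z^*(u)$ are $\mathbf D_1/\mathsf V\mathbf D_0$ and $(\mathsf V\mathbf D_1/p\mathbf D_0)^{-1}$. The two quotients are $\mathsf V(B/A)$ and $\mathsf V^2(B/\tau A)$. This gives the values at $0$.

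Let $y\in\Lambda^+\setminus\Lambda^-$, so that $py$ is a homomorphism over $C$. Let $t$ be a parameter at $P\in C$. The Dieudonn\'e functor over $\F[t]/t^j$ is fully faithful \cite{dJM}. So $y$ lifts modulo $t^j$ exactly when the map of crystals given by $py$ is divisible by $p$ over the divided power envelope. This means that it vanishes modulo $(p,t^{pj})$. Its component in $\mathbf D_0$ vanishes to order $v_P(y\bmod\bar A)$. Its component in $\mathbf D_1$ is the image of this one under $\mathsf F$, so it vanishes to at least that order. For $pu$, the two orders are $v_P(u|_{\bar A})$ and $p^{-1}v_P(u|_{\bar B})$, and the second is the minimum. This proves \eqref{eq:mult}.

If $a=0$, then $\Phi=\beta1_{\{0\}}$ and $\Phi^*=-\beta$, and the proposition follows. Let $a\geq1$. For a subspace $H\subset U$, let $s(H)=\sum_Ps_P(H)$ be the sum of $\Phi$ over the lines of $H$. We will prove that, for $0\neq u\in U^*$ with kernel $H$,
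\begin{equation}\label{eq:moore}
s(U)=-\alpha+\frac{Q^a-1}{Q-1}\beta,\qquad s(H)+Q^{a-1}\Phi^*(u)=-\alpha+\frac{Q^{a-1}-1}{Q-1}\beta.
\end{equation}
These identities give
\[\Phi(0)+(Q-1)s(U)=-Q^a\Phi^*(0),\qquad\Phi(0)+Qs(H)-s(U)=-Q^a\Phi^*(u).\]
The left sides are the values of the finite Fourier transform of $\Phi$. So \eqref{eq:moore} implies the proposition.

\emph{Step 3: Moore determinants.} Work over the completed perfect local ring $R$ at $P$. Choose $b\in\bar B$ with $\bar B=\bar A\oplus Rb=\tau\bar A\oplus Rb$, and such that $v_P(u(b))$ equals $z:=v_P(u|_{\bar B})$. For $x\in\bar A$, write $x=\tau(\varphi x)+l(x)b$. Then $\varphi$ is a semilinear bijection of $\bar A$. So its fixed points form an $\mathbb F_Q$-structure $U'$ of $\bar A$. For $x\in U'$ we have
\[x-\tau x=l(x)b,\qquad u(x)-u(x)^Q=l(x)u(b).\]
As $\bar A$ contains no non-zero vector of $U$, the form $l$ is injective on $U'$. Congruence modulo the maximal ideal identifies the $x\in U'$ with $v_P(l(x))>0$ with the $y\in U$ with $v_P(y\bmod\bar A)>0$. By the first equation, it preserves these valuations. Let $l_j$ be the linear form on $\bar A$ that equals $l^{Q^j}$ on $U'$. Moore's determinant formula gives
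\[v_P\det(l_0,\dots,l_{a-1})=\sum_{x\in\mathbb P(U')}v_P(l(x))=s_P(U).\]
Next, we have
\[\sum_{x\in\mathbb P(U')}v_P(u(x))=s_P(H)+z\,\frac{Q^a-1}{Q-1}.\]
Indeed, if $z=0$, the positive terms correspond to the lines of $H$ and equal $v_P(l(x))$. If $z>0$, then $v_P(u(x))=v_P(l(x))+z$ and $s_P(H)=s_P(U)$. By row operations, the Moore determinant of $u$ is $\pm\det(u,l_0,\dots,l_{a-2})\,u(b)^{(Q^{a-1}-1)/(Q-1)}$. Hence
\[v_P\det(u,l_0,\dots,l_{a-2})=s_P(H)+Q^{a-1}z.\]
At the generic point, the common kernel of $l_0,\dots,l_{j-1}$ is $\bar A\cap\dots\cap\tau^j\bar A$. On it, $l_j$ is the natural map to $\tau^j(\bar B/\tau\bar A)$. So the two determinants are the local expressions of rational sections of $(\det\bar A)^{-1}\otimes\bigotimes_j\tau^j(\bar B/\tau\bar A)$, with $j<a$ and $j<a-1$ respectively. Taking degrees gives \eqref{eq:moore}.
\end{proof}

We apply this to $\mathbb X_{d+1}=\mathbb X_d\times\mathbb E$. Fourier inversion in the last coordinate gives, for curves in $\N^{GL}_{d+1}$ and $0\neq u\in\M$,
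\begin{equation}\label{eq:vertical}
\int_\M\deg_C\Z(y,1)\,\psi_F((y,u))\,dy+\int_F\deg_C\Z^*(u,c)\,\psi_F(-c)\,dc=0.
\end{equation}

\subsection{A family of extensions}\label{ss:ext}
Let $x\in\N_d(O_{\Cp})$, with group $X$ and Tate lattice $\Lambda$, and put $M=\Lambda[1/p]$. By \cite[Theorem B]{SW}, $p$-divisible groups over $O_{\Cp}$ are equivalent to pairs consisting of a Tate module and its Hodge--Tate subspace. So there is a one-dimensional $\G\to X$ with the same Tate module and with rational Lie algebra $\Lie(X)_1[1/p]$. The logarithm sequences identify its generic fiber $\G_\eta$ with the preimage of this line under $\log_X$.

Fix a generator $t_0$ of $T\E$. Universal covers depend only on the isogeny class modulo $p$. So evaluation at $t_0$ embeds both $M$ and $\M$ in the universal cover $\tilde X$. Both land in $\tilde\G$. The space $\G_\eta=\tilde\G/\Lambda$ is a disjoint union of open discs.

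Each disc contains a point of $\M$. To see this, take a non-zero $F$-linear form on the rational Tate module of the \'etale quotient of $\G$. By the classification, it comes from a quasi-homomorphism $X\to\E$, which is non-zero on $\M$. So $\M$ surjects onto this Tate module.

For $\delta\in\tilde\G$, consider the lattice $\Lambda+O(\delta,t_0)\subset\tilde X\times\tilde\E$. Because $\log_X\delta\in\Lie(X)_1[1/p]$, the cokernel of its quasi-logarithm is an extension of $\Lie(\E)[1/p]$ by $\Lie(X)[1/p]$. The corresponding logarithm sequence is exact by the snake lemma. These are the conditions describing the RZ space at infinite level \cite[\S6.3, \S6.5]{SW}. By \cite[Proposition 10.2.3]{SW2}, we obtain a morphism of rigid spaces
\[\G_\eta\longrightarrow(\N^{GL}_{d+1})_\eta,\qquad\delta\longmapsto X_\delta.\]
It parametrizes the framed groups whose Tate module is an extension of that of $\E$ by that of $X$. Translation by $y\in\M$ corresponds to the change of framing $(w,c)\mapsto(w+cy,c)$. The framings have height zero because every disc meets $\M$. The period of $(y,1)$ is a unit times $\log(y-\delta)$. So $\Z(y,1)$ pulls back to the reduced point $\delta=y$.

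\subsection{CM points}
Let $K$ act on $\M$ as in \S\ref{ss:hankel}. Assume that $\ell_x$ is an eigenvector of $K$, for a character factoring through $K_i$. Then $K$ acts on $X$ up to isogeny. If $K_i$ were split, then $\ker\ell_x$ would be the orthogonal complement of an isotropic subspace. Such a subspace cannot embed in the split space $M$. So $i$ is inert. The other factors of $M$ and $\M$ agree, and therefore $M\cong\M^{(i)}$. Write $v_\delta(D)$ for the valuation at $X_\delta$ of a local equation of a divisor $D$.

\begin{prop}\label{prop:horizontal}
For $\delta\in M/\Lambda$ and a generator $u$ of $\M$,
\[\int_\M v_\delta(\Z(y,1))\,\psi_F((y,u))\,dy+\int_Fv_\delta(\Z^*(u,c))\,\psi_F(-c)\,dc=\mathsf e_i^{-1}\,\mathcal A_i1_{\delta+\Lambda}(u).\]
\end{prop}

\begin{proof}
\emph{Step 1: The left side as a function on discs.} Denote the left side by $H(\delta)$, for any $\delta\in\G(O_{\Cp})$. The integrands have compact support and at worst logarithmic singularities. By equivariance,
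\[H(\delta+y)=\psi_F((y,u))H(\delta)\qquad(y\in\M).\]
Let $h$ be the valuation of a coordinate on the identity component of $\G$, extended by zero to the other components.

Let $\Delta\subset\G_\eta$ be a large closed disc. Choose a semistable model of $\Delta$, obtained by blowing up the standard one, that maps to $\N_{d+1}^{GL}$. The divisors $\Z^*(u,c)$ do not meet $\Delta$, since $\ell_x(u)\neq0$. So the functions
\[v_\delta(\Z(y,1))-1_\Delta(y)h(\delta-y)\qquad\text{and}\qquad v_\delta(\Z^*(u,c))\]
of $\delta\in\Delta$ come from vertical divisors on the model. On the complete components of the special fiber, these have the same degrees as $\Z(y,1)$ and $\Z^*(u,c)$. Such functions span a finite-dimensional space, and those of degree zero on all complete components are constant. By \eqref{eq:vertical}, the function
\[H(\delta)-\int_{y\in\Delta}h(\delta-y)\psi_F((y,u))\,dy\]
is therefore constant on $\Delta$. For large $\Delta$, some $y$ with $\psi_F((y,u))\neq1$ preserves $\Delta$. So the constant is zero. Integrating over large lattices, we get
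\begin{equation}\label{eq:H}
H(\delta)=\int_\M h(\delta-y)\psi_F((y,u))\,dy.
\end{equation}

\emph{Step 2: Valuations.} Put $q=q_i$. The connected part $\G^\circ$ has rational Tate module $M_i$ and is isogenous to a Lubin--Tate group of $K_i$. For a lattice $L\subset M_i$, let $h_L$ be the valuation of a coordinate on $\tilde\G^\circ/L$. The product formula for isogenies gives $h_L(w)=\sum_{t\in L/L'}h_{L'}(w+t)$ for $L'\subset L$. For $w\neq0$, the Newton polygon of the Lubin--Tate series shows that $h_L(w)/\vol(L)$ is constant for small $O_{K_i}$-lattices $L$. Call this value $\tilde h(w)$. Then
\[h_L(w)=\int_L\tilde h(w+t)\,dt,\qquad\tilde h(w+w')\geq\min(\tilde h(w),\tilde h(w')),\qquad\tilde h(bw)=|b|_{K_i}^{-1}\tilde h(w).\]
A non-zero point killed by a uniformizer has valuation $1/(\mathsf e_i(q^2-1))$. Hence
\[\tilde h(t)=c\,q^{\lev(t)}\quad(t\in M_i),\qquad c=\frac1{\mathsf e_i(1-q^{-2})}.\]
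By homogeneity, $\tilde h(y)=c'q^{\lev(y)}$ on $\M_i$ for some $c'>0$.

We claim that $c'=c$. The ratio does not change if we pass to the $i$-th isogeny factor of $X$ and rescale its polarization by an element of $K_{0,i}^\times$. So we may assume that $K=K_i$. Put $\mu(y)=v_x(\Z(y))$, and restrict $h$ to $\M$. At $\delta=0$, identity \eqref{eq:H} says that $\hat\mu+\mu=\hat h$ away from $0$. Taking Fourier transforms of distributions shows that $\mu+\hat\mu-h$ is constant. So $\hat h-h$ is constant away from $0$.

Let $B_\beta=\{y\in\M_i\mid\lev(y)\geq\beta\}$, for $\beta$ of the parity of the levels in $\M_i$. Then $\hat1_{B_\beta}=q^{-\beta}1_{B_{-\beta}}$. For large $y$ we have $h(y)=c'q^{\lev(y)}$. Near $0$ we have $h=v\circ\log$, which is $\mathsf e_i^{-1}\sum_{\beta\geq0}1_{B_\beta}$ up to a constant. For large $y$, this gives
\[\hat h(y)=\mathsf e_i^{-1}\sum_{\beta\geq-\lev(y)}q^{-\beta}=c\,q^{\lev(y)}.\]
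The claim follows.

\emph{Step 3: Evaluation.} We return to general $K$. By \eqref{eq:H} and Step 2,
\[H(\delta)=\int_{\delta+\Lambda}\psi_F((t^i,u^i))\int_{\M_i}\tilde h(t_i-y)\psi_F((y,u_i))\,dy\,dt.\]
The levels $\alpha=\lev(t_i)$ and $\lev(y)$ have opposite parities. Therefore
\[\tilde h(t_i-y)=c\min(q^\alpha,q^{\lev(y)})=c\Big(\sum_{\beta\leq\alpha-1}(q^\beta-q^{\beta-2})1_{B_\beta}(y)+(q^\alpha-q^{\alpha-1})1_{B_{\alpha+1}}(y)\Big).\]
Put $\nu=\alpha+\lev(u_i)$. The inner integral vanishes for $\nu<-1$. Otherwise it equals
\[c\Big((1-q^{-2})\frac{\nu+1}2+q^{-1}(1-q^{-1})\Big)=\mathsf e_i^{-1}\kappa_i(\nu).\qedhere\]
\end{proof}

\section{Arithmetic Fundamental Lemma}

We describe the closures in \S\ref{ss:closures} and prove properness in \S\ref{ss:proper}. We then define $\Int_k$ (\S\ref{ss:levelk}), deal with vertical components (\S\ref{ss:vertical}), and run the induction (\S\ref{ss:proof}). From now on $V=\V$. The notation $d,\lambda,e,f$ is that of \S\ref{ss:unitary}.

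\subsection{Description of the closures}\label{ss:closures}
The \emph{model} of a reduced closed subspace of a generic fiber is the flat closed formal subscheme with that generic fiber. It is unique, but it need not exist. A \emph{modification} is a locally projective morphism from a flat formal scheme that is an isomorphism on generic fibers.

\begin{lem}\label{lem:tate}
Let $\varphi:G\to X$ be a homomorphism of $p$-divisible groups over a flat formal scheme that is locally formally of finite type over $\breve O$. Assume that $\varphi$ is injective on the generic fiber, and that its kernel has order $\leq p^h$ at all closed points. Then, on a canonical modification, the closures $H_j$ of $\varphi(G[p^j])$ are finite flat for $j\leq2h$, and $p^{-2h}\varphi:G\to X/H_{2h}$ is a closed immersion.
\end{lem}

\begin{proof}
Take the closure of the generic fiber in the product of the Hilbert schemes of the $X[p^j]$. By flatness, $\varphi_j=p^{-j}\varphi:G\to X/H_j$ is a homomorphism. Fix a closed point, and let $p^{h_j}$ be the order of $\ker\varphi_j$ there. Put $H=H_{j+2}/H_j$. Comparing orders gives $h_{j+2}\leq h_j$, with equality only if $H$ lies in the image of $\varphi_j$ at this point.

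Suppose that equality holds. Then the fiber of $H$ is the $p^2$-torsion of that image. Lift the point to a finite extension of $\breve O$. By the fibral criterion for flatness, $H$ is then a truncated Barsotti--Tate group of level $2$, with the same height and dimension as $G$. Such a group is the $p^2$-torsion of a $p$-divisible group \cite[Th\'eor\`eme 4.4]{Ill}. So it has the same discriminant as $G[p^2]$ by \cite[Proposition 2]{Tate}. The generic isomorphism $G[p^2]\to H$ is therefore an isomorphism, and $h_j=0$. It follows that $h_{2h}=0$.
\end{proof}

The cokernel of $p^{-2h}\varphi$ has Tate module $TX/TG$. Kernels are obtained by duality. Framings pass to these groups. The heights of the framings are additive, because $H_j$ and $G[p^j]$ have the same order. If $\varphi$ is injective on the framing objects up to isogeny, then it has a retraction up to a power of $p$ on every quasi-compact part of the reduced locus. So the bound $h$ exists there.

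For a lattice $L\subset E_k$, let $S_L\subset(\N_n)_\eta$ be the locus where $\ell_x(E_k)=0$ and $\Lambda_x\cap E_k=L$. It is the open and closed part of $\Z(L)_\eta$ on which $L\otimes\E[p]\to X[p]$ is injective. So it has a model. For $k\leq r$, apply Lemma \ref{lem:tate} twice over each quasi-compact open. We obtain a group $X^{(k)}$ with Tate lattice $\Lambda_x^{(k)}$ on a modification. It defines a map to $\N_d$, because its polarization is principal at all points of the generic fiber. On periods, $S_L\to(\N_d)_\eta$ is a linear projection, so it is smooth.

Taking images shows that the graph of this map has a model
\[\mathcal S_L\subset\N_d\times\N_n,\]
which is proper over $\N_n$. For $L\in\mathcal L$, the same construction gives a smooth map $S_L\to(\N_m)_\eta$. Its graph has a model $\mathcal S_L\subset\mathcal S_{L\cap E_r}\cap(\N_m\times\N_n)$.

\begin{prop}\label{prop:closure}
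For $L\in\mathcal L$, we have $\Z_L=\mathcal S_L$.
\end{prop}

\begin{proof}
The formal scheme $\Z(L)^\dagger$ is flat, and its generic fiber is open in the smooth space $S_L$. So it suffices to show that it meets every connected component of $S_L$. We may assume $r\geq1$.

Given $x\in S_L$, consider the fiber of $S_{Oe_1}\to(\N_{n-2})_\eta$ through $x$. Its periods lie on an affine line. The whole line is admissible, since extensions of trivial bundles on the Fargues--Fontaine curve are trivial. Passing to the extension $\Lambda_x/Oe_1$ maps the fiber to the space $\G_\eta$ of \S\ref{ss:ext} for $X^{(1)}$. This is a map between \'etale coverings of the line. So the component of $x$ contains a point above some $y\in\V_1$. That point is an $N_1$-translate of $\E^2\times X^{(1)}$.

Keep this splitting and repeat the argument for $X^{(1)}$. These moves do not change $X^{(r)}$, and $\Lambda_x\cap E_{r+1}$ is locally constant along them. So they stay in one component of $S_L$. They end at a $U_r$-translate of $\E^{2r}\times X^{(r)}$, which lies in $\Z(L)^\dagger$.
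\end{proof}

\subsection{Properness}\label{ss:proper}
For a relevant pair $\bL$ of level $k$, put $\mathcal W(\bL)=\mathcal S_{L_1}\times_{\N_d}\mathcal S_{L_2}$. We denote its points by $(x',x_1,x_2)$ and its groups by $X',X_1,X_2$. For $g\in G_k$, let $\mathcal I(\bL,g)\subset\mathcal W(\bL)$ be the locus $x_1=g^\sharp x_2$.

\begin{prop}\label{prop:proper}
\begin{enumerate}
\item Only finitely many $\bL$ have $\mathcal I(\bL,g)\neq\emptyset$ for some $g$. There is a quasi-compact open $\mathcal U_0\subset\N_n\times\N_n$ such that all $\mathcal I(\bL,g)$ lie over $\mathcal U=G_k\mathcal U_0$.
\item If $(g,u)$ is regular, then the locus $x'\in\Z(u)$ in $\mathcal I(\bL,g)$ is a proper scheme.
\item If $g$ has separable characteristic polynomial, then $\coprod_\bL\mathcal I(\bL,g)$ is a $p$-adic formal scheme that is quasi-compact modulo $T$. Its generic fiber is reduced of dimension zero. Its $\Cp$-points form $\mathsf e_i\mathsf f_i$ copies of the set $\mathcal C(g)$ for $\V_k^{(i)}$, for each inert $i$.
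\end{enumerate}
\end{prop}

\begin{proof}
At a closed point of $\mathcal I(\bL,g)$, the lattice $\Xi_{x_1}$ contains $L_1+g^\sharp L_2$. Lemma \ref{lem:bounded} gives the finiteness. It also bounds the kernels of $L_j\otimes\mathbb E\to X_j$, and hence the degrees of the isogenies in Lemma \ref{lem:tate}. So both $\Xi_{x_j}$ have bounded distance from $\bigoplus_{i\leq k}(Oe_i\oplus Of_i)\oplus\Xi_{x'}$. This proves (1).

It also shows that $g$ moves $\Xi_{x'}$ by a bounded distance $c$. This gives quasi-compactness modulo $T$ in (3). In (2), the vectors $p^{cj}g^ju$ lie in $\Xi_{x'}$ and span a lattice. So the reduced locus is proper.

Over a complete discrete valuation ring mapping to $\mathcal I(\bL,g)$, all of $\V_k^\perp$ lifts to each $X_j$ up to a power of $p$. So $X_j$ is isogenous to $\E^{2k}\times X'$, compatibly with the framings. Hence $g$ is a quasi-endomorphism of $X'$.

In (2), all of $\V_k$ therefore lifts up to a power of $p$. This is impossible in characteristic $0$, and it makes $X'$ supersingular in characteristic $p$. In (3), the group $X'$ has complex multiplication. In characteristic $p$, its Newton polygon is then constant, hence supersingular. In both cases, every $\F[[t]]$-point factors through the reduced locus. So the special fiber is a scheme. This proves (2) and the first assertion of (3).

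The generic fiber of $\mathcal I(\bL,g)$ is \'etale over the scheme of periods that vanish on $\V_k^\perp$ and are eigenvectors of $g$ on $\V_k$. This scheme is finite and reduced. We saw that only inert $i$ occur. Each has $\mathsf e_i\mathsf f_i$ eigenlines. These are weakly admissible, because the Harder--Narasimhan filtration is $K$-stable. The Tate lattices identify the points above such a line with $\mathcal C(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
The intersection in question is closed in the locus of Proposition \ref{prop:proper} (2) for $\bL=(L_1\cap E_r,L_2\cap E_r)$ and $u=e_{r+1}$. These loci involve finitely many lattices $\Xi_{x_j}$, and each of them contains finitely many $L\in\mathcal L$.
\end{proof}

\subsection{Intersection numbers of level $k$}\label{ss:levelk}
For a coherent sheaf $\mathcal H$ on $\N_n\times\N_n$ whose support meets $\Gamma=\Gamma_{g^\sharp}$ in a proper scheme, put $\langle\mathcal H\rangle_g=\chi(\mathcal H\otimes^{\mathbb L}\mathcal O_\Gamma)$. For a subspace $Y$ of the generic fiber, $\langle Y\rangle_g$ refers to the structure sheaf of its model.

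The graph is regularly embedded of codimension $n-1$. The spectral sequence for the filtration by the powers of its ideal gives
\begin{equation}\label{eq:cone}
[\mathcal H\otimes^{\mathbb L}\mathcal O_\Gamma]=0^*[\mathrm{gr}\,\mathcal H]
\end{equation}
in the Grothendieck group of coherent sheaves on the intersection. Here $0$ is the zero section of the normal bundle. The same formula holds on formal schemes that are proper over $\N_n\times\N_n$. If the intersection is a scheme, or the completion of one, it shows that intersecting with $\Gamma$ lowers the filtration by dimension by $n-1$. In particular, $\langle\mathcal H\rangle_g=0$ if $\dim\mathrm{supp}\,\mathcal H\leq n-2$.

The space $Y(\bL)=\mathcal W(\bL)_\eta$ is smooth of dimension $n-1$ and closed in $(\N_n\times\N_n)_\eta$. By Lemma \ref{lem:tate}, the lattices $\Lambda_{x_j}^{(k-1)}/Oe$ belong to groups $P_j$ on a modification of the flat part of $\mathcal W(\bL)$. On Tate modules, these are extensions of $\E$ by $X'$. They are framed by $\V_k\oplus Ff$.

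Apply the lemma again to form their Baer difference $\ker(P_1\times P_2\to\E)/X'$. We frame it by $(y_1+cf,y_2+cf)\mapsto(y_2-y_1,c)$. This gives a map
\[\mathcal Y(\bL)\longrightarrow\N^{GL}_{d+1}\]
from a modification $\mathcal Y(\bL)$. The construction works over every quasi-compact open of $\N_n\times\N_n$. It works $G_k$-equivariantly over $\mathcal U$. Let $\D_\bL(y)$ and $\D^*_\bL(u,c)$ be the pullbacks of $\Z(y,1)$ and $\Z^*(u,c)$.

We describe their generic fibers. That of $\D^*_\bL(u,c)$ is the locus where $u$ lifts to $X'$ and
\[c\equiv c_2-c_1\bmod O,\qquad\text{where }u+c_je\in\Lambda_{x_j}^{(k-1)}.\]
That of $\D_\bL(p^\lambda y)$ is the locus where $f\mapsto f+p^\lambda y$ induces an isomorphism of extensions $P_1\to P_2$. Then $\bn_k(y,z)$ respects the periods, and it respects the Tate lattices for exactly one class of $z$. Hence
\begin{equation}\label{eq:Dy}
\D_\bL(p^\lambda y)_\eta=\coprod_{z\in F^-/p^{-2\lambda}\vartheta\mathbb Z_p}\big\{X_2^{(k-1)}=\bn_k(y,z)X_1^{(k-1)}\big\}.
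\end{equation}
Both generic fibers are smooth divisors, being locally defined by a linear equation in the periods. So both pullbacks are Cartier divisors. For regular $(g,u)$ of level $k\geq1$, define
\begin{equation}\label{eq:Intk}
\Int_k(g,u)=\sum_\bL b(\bL)\sum_{c\in F/O}\psi_F(-c)\,\big\langle\D^*_\bL(p^{-\lambda}u,c)_\eta\big\rangle_g.
\end{equation}
This is a finite sum by Proposition \ref{prop:proper}.

The weights in \eqref{eq:Intk} are those of \eqref{eq:Ok}, evaluated on Tate lattices. As in the proof of Lemma \ref{lem:unitary}, the cycle defining $\Int_{k-1}(\cdot,e_k)$ is thus the sum of the loci $X_1^{(k-1)}=X_2^{(k-1)}$ in $Y(\bL)$, with weights $b(\bL)p^{-2\lambda(d+1)}$. By \eqref{eq:Dy}, we get for regular $(g,y)$ that
\begin{equation}\label{eq:Intflat}
\Int_{k-1}^\flat(g,y)=\sum_\bL b(\bL)\,p^{-2\lambda d}\,\big\langle\D_\bL(p^\lambda y)_\eta\big\rangle_g.
\end{equation}
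The preimage of $\Gamma$ in $\D_\bL(y)$ is again a proper scheme. Indeed, on this divisor $y$ lies in $p^{-c}\Xi_{x'}$, with $c$ uniform over $\mathcal U$ by equivariance.

\subsection{Vertical components}\label{ss:vertical}
We have to compare the Cartier divisors with the models of their generic fibers.

\begin{lem}\label{lem:dimension}
Let $0\neq u\in\V_k$. Let $A$ be an integral quotient of a complete local ring of the locus $x'\in\Z(u)$ in $\mathcal W(\bL)\otimes\F$. If $X'$ is not supersingular over $\mathrm{Frac}(A)$, then $\dim A\leq n-2$.
\end{lem}

\begin{proof}
By the construction of $\mathcal S_L$, there is a finite extension $\mathsf k$ of $\mathrm{Frac}(A)$ over which $X'$ is isogenous to the subquotient $E_k^\perp/E_k$ of each $X_j$. Let $\Omega$ be an algebraic closure of $\mathsf k$, and let $t=(t_1,\dots,t_l)$ be a system of parameters of $A$. Taylor expansion $t\mapsto t+\zeta$ maps $\mathrm{Frac}(\F[[t]])$ to $\Omega[[\zeta]]$. Let $B$ be the local factor of $\mathsf k\otimes_{\F[[t]]}\Omega[[\zeta]]$ given by the inclusion $\mathsf k\subset\Omega$. It has dimension $l$. It receives the map $\alpha:\mathsf k\to B$ from the first factor, and the constant map $\alpha_0:\mathsf k\subset\Omega\to B$.

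Suppose that, in an integral quotient of $B$, these maps agree on a system of parameters $s$ of a complete local subring of $A$. Then they agree on the subring. Indeed, $\F[[s]]$ is generated by $s$ over its $p^j$-th powers for every $j$, and elements that are algebraic over $\Omega$ are constant. Since $\dim(\Z(u)\otimes\F)=d-2$, we can therefore make $\alpha^*X'$ constant by imposing $d-2$ equations on $B$.

The hermitian space $\Hom^0_O(\E,X_{j,\Omega})$ is non-degenerate. Choose $k$ homomorphisms in it that pair perfectly with $E_k$. By Grothendieck--Messing theory, each one lifts on the zero locus of one equation, as in \cite[Proposition 3.5]{KR}. Altogether we impose $d-2+2k=n-2$ equations. We obtain an integral quotient $B'$ of dimension $\geq l-(n-2)$ over which each $\alpha^*X_j$ is isogenous, with its additional structure, to the constant group $\E^{2k}\times X'_\Omega$.

For signature $(n-1,1)$, the non-basic RZ spaces have zero-dimensional reduced locus \cite{GHN}. So the deformations $\alpha^*X_j$ are trivial over $B'$. The Kodaira--Spencer map of $\N_n$ is an isomorphism, so $\alpha$ and $\alpha_0$ agree as maps $A\to B'$. Then $\zeta=0$ in $B'$, and $\dim B'=0$.
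\end{proof}

Let $D$ be a divisor $\D^*_\bL(u,c)$ with $u\neq0$. By the lemma, its vertical part has an image of dimension $\leq n-2$ outside $\N_{n,\mathrm{red}}\times\N_{n,\mathrm{red}}$. The same holds for $D=\D_\bL(y)$ if $y$ avoids a countable set. Indeed, a countable affine cover of $\mathcal Y(\bL)$ has countably many vertical components. One that is contained in both $\D_\bL(y)$ and $\D_\bL(y')$ lies over some $\Z(p^j(y-y'))$, so the lemma applies to it.

Let $\pi$ be the projection to $\N_n\times\N_n$. For these $D$, formula \eqref{eq:cone} gives
\begin{equation}\label{eq:error}
\langle R\pi_*\mathcal O_D\rangle_g=\langle D_\eta\rangle_g+\sum_{\Xi_1,\Xi_2\text{ modular}}\mathrm{mult}(D;\Xi_1,\Xi_2)\,\langle\mathcal O_{\mathcal V(\Xi_1)\times\mathcal V(\Xi_2)}\rangle_g.
\end{equation}
The multiplicities are coefficients of the cycle $\pi_*[D]$. They do not depend on the modification. The sum is empty for even $n$. For odd $n$, we keep track of it as follows.

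\begin{defn}
A function of level $k$ is \emph{negligible} if it is a finite sum of functions
\begin{equation}\label{eq:negligible}
(g,u)\longmapsto\int_{G_k}\beta(h^{-1}u)\int_{U_k\times U_k}\varphi(h^{-1}x_1^{-1}g^\sharp x_2h)\,\psi_u(x_1^{-1}x_2)\,dx_1\,dx_2\,dh.
\end{equation}
Here $\beta$ is locally constant on $\V_k\setminus\{0\}$, and $\varphi\in C_c^\infty(G_0)$ is left invariant under the stabilizer of a modular lattice $\Xi$ that contains $e_1$.
\end{defn}

\begin{lem}\label{lem:negligible}
\begin{enumerate}
\item Let $\Xi\ni e_1$ be modular. If $\psi_u$ is trivial on the stabilizer of $\Xi$ in $U_k$, then $u\in\Xi^{(k)}$. This is impossible for $k=r$ and $u=e_{r+1}$. In particular, negligible functions vanish there.
\item If $\Phi$ is negligible of level $k-1$, then $\mathcal F\Phi^\flat$ is negligible of level $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) After a translation by $U_k$, we have $\Xi=\bigoplus_i(p^{-\lambda_i}Oe_i\oplus p^{\lambda_i+1}Of_i)\oplus\Xi^{(k)}$ with $\lambda_1\geq0$. The stabilizer contains $\bn_i(y,0)$ for $y\in p^{-\lambda_i-1}\Xi^{(i)}$. Triviality of $\psi_u$ gives $\lambda_1\leq\dots\leq\lambda_k$ and $u\in p^{\lambda_k}\Xi^{(k)}$. A modular lattice contains no vector of norm $1$.

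(2) The map $(x_1,g,x_2)\mapsto x_1g^\sharp x_2$ is a closed embedding. Its image is the part of the open Bruhat cell with prescribed principal minors. Evaluate \eqref{eq:negligible} in level $k-1$ at $(g_1,e_k)$, where $g_1=w_kg\bn_k(y,z)$. The inner integral vanishes unless $h^{-1}g_1h$ lies in a fixed compact set and, by (1), $h^{-1}e_k\in\Xi^{(k-1)}$. Since $(g_1e_k,e_k)=a_k$, the vector $h^{-1}e_k$ is also bounded away from $0$.

So $h$ lies in a fixed compact subset of $N_kG_k\backslash G_{k-1}$. The integral is therefore a finite linear combination of integrals over $N_kG_k$, with $\beta=1$ and with $\varphi$ replaced by conjugates under $G_{k-1}$. Such a conjugation preserves the condition $e_1\in\Xi$. For fixed $g$, the integral over $G_k$ has compact support modulo $T$. So $\Phi^\flat=\phi^T$ for a Schwartz function $\phi$. By Lemma \ref{lem:hankel} (2), we obtain $\mathcal F\Phi^\flat$ by integrating over $\bn_k(y,z)$ against $\psi_u$ inside the integral over $G_k$. The two integrals over $N_k$ enlarge $U_{k-1}\times U_{k-1}$ to $U_k\times U_k$, which gives the form \eqref{eq:negligible}.
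\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (2)}\label{ss:proof}

\begin{thm}\label{thm:levelk}
For $0\leq k\leq r$, the difference $D_k-\Int_k$ agrees with a negligible function on the strongly regular pairs.
\end{thm}

\begin{proof}
The case $k=0$ is Theorem \ref{thm:input}. By \eqref{eq:recursion} and Lemmas \ref{lem:match} and \ref{lem:negligible} (2), it suffices to prove that
\begin{equation}\label{eq:goal}
\Int_k+\mathcal F\Int_{k-1}^\flat=\sum_{i\text{ inert}}\mathsf f_i\,\mathcal A_i\rO_{k-1}^\flat-R
\end{equation}
for a negligible function $R$.

Fix $g$ with separable characteristic polynomial. Let $I\subset\mathcal Y(\bL)$ be the preimage of $\Gamma$. Choose a discrete cocompact free subgroup $T_0\subset T$, small enough for $I\to T_0\backslash I$ to be a local isomorphism. By Proposition \ref{prop:proper} (3), the quotient is a proper $p$-adic formal scheme with finite generic fiber. So it is glued from a finite flat $\breve O$-scheme and a proper scheme killed by a power of $p$. In particular, it is algebraizable.

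By \eqref{eq:cone}, the class of $\mathcal O_{\mathcal Y(\bL)}\otimes^{\mathbb L}\mathcal O_\Gamma$ on $T_0\backslash I$ is represented by a one-cycle, up to zero-cycles. Its horizontal components have multiplicity one, because the generic intersection is transversal. Lift this cycle to a finite one-cycle $C_\bL$ on $I$. Zero-cycles pair trivially with Cartier divisors. So for each of our divisors $D$,
\[\langle R\pi_*\mathcal O_D\rangle_g=\sum_{t\in T_0}D\cdot tC_\bL.\]
Put
\begin{align*}
\phi(y)&=\sum_\bL b(\bL)\,p^{-2\lambda d}\,\D_\bL(p^\lambda y)\cdot C_\bL,\\
\phi^*(u)&=\sum_\bL b(\bL)\sum_{c\in F/O}\psi_F(-c)\,\D_\bL^*(p^{-\lambda}u,c)\cdot C_\bL.
\end{align*}
These functions have compact support and at worst logarithmic singularities.

We compute $\hat\phi+\phi^*$ one component of $C_\bL$ at a time. The vertical curves contribute zero by \eqref{eq:vertical}. A geometric point of a horizontal component corresponds to an inert $i$, an eigenline, and an element of $\mathcal C(g)$. The Baer difference at this point is the group $X_\delta$ of \S\ref{ss:ext}, with $\Lambda'$ and $\delta$ as in \S\ref{ss:unitary}. By Proposition \ref{prop:horizontal}, the point contributes
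\[\mathsf e_i^{-1}b(\bL)\,\mathcal A_i1_{\delta+\Lambda'}(p^{-\lambda}u)=\mathsf e_i^{-1}\mathcal A_i\big(b(\bL)p^{-2\lambda d}1_{\delta+\Lambda'}(p^\lambda\,\cdot\,)\big)(u).\]
Normalize $\vol(T/T_0)=1$ and integrate over $T$. There are $\mathsf e_i\mathsf f_i$ eigenlines for each $i$. So \eqref{eq:Oflat} and Lemma \ref{lem:hankel} (2) give
\[\mathcal F(\phi^T)+(\phi^*)^T=\sum_i\mathsf f_i\,\mathcal A_i\rO^\flat_{k-1}.\]

By equivariance, the sums of $\phi$ and $\phi^*$ over $T_0$ are $T$-invariant, so they equal $\phi^T$ and $(\phi^*)^T$. Now \eqref{eq:Intk}, \eqref{eq:Intflat} and \eqref{eq:error} give \eqref{eq:goal} with
\[R(g,u)=\sum_{\Xi_1,\Xi_2}c_u(\Xi_1,\Xi_2)\,\langle\mathcal O_{\mathcal V(\Xi_1)\times\mathcal V(\Xi_2)}\rangle_g,\]
where
\begin{multline*}
c_u(\Xi_1,\Xi_2)=\sum_\bL b(\bL)\Big(\int_{\V_k}\mathrm{mult}(\D_\bL(y);\Xi_1,\Xi_2)\,\psi_F((y,p^{-\lambda}u))\,dy\\
+\int_F\mathrm{mult}(\D^*_\bL(p^{-\lambda}u,c);\Xi_1,\Xi_2)\,\psi_F(-c)\,dc\Big).
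\end{multline*}

It remains to see that $R$ is negligible. The coefficient $c_u$ is locally constant in $u\neq0$, and it vanishes unless $e_1\in\Xi_1$. Let $U_k$ act on the second factor. An element of $U_{k-1}$ multiplies $\theta(L_2)$ by its character value and does not change $P_2$. An element $\bn_k(y,z)$ fixes $L_2$ and shifts the Baer difference by $p^\lambda y$. The first factor behaves in the same way with opposite signs. Hence
\[c_u(x_1h\Xi_1,x_2h\Xi_2)=\psi_u(x_1^{-1}x_2)\,c_{h^{-1}u}(\Xi_1,\Xi_2)\qquad(x_j\in U_k,\ h\in G_k).\]
Only finitely many orbits of $(U_k\times U_k)\rtimes G_k$ on the pairs $(\Xi_1,\Xi_2)$ meet $\mathcal U$, and their stabilizers are compact. The sum over one orbit has the form \eqref{eq:negligible}. Here $\beta(u)$ is a multiple of $c_u(\Xi_1,\Xi_2)$, and $\varphi(h)=\chi(\mathcal O_{\mathcal V(\Xi_1)\times\mathcal V(\Xi_2)}\otimes^{\mathbb L}\mathcal O_{\Gamma_h})$.
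\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
We first show that $\Int(g^\sharp)=\Int_r(g,e_{r+1})$. Only $\lambda=0$ contributes to \eqref{eq:Intk} for $u=e_{r+1}$, so
\[\Int_r(g,e_{r+1})=\sum_{L_1,L_2\in\mathcal L}\theta(L_1)^{-1}\theta(L_2)\,\big\langle S_{L_1}\times_{(\N_m)_\eta}S_{L_2}\big\rangle_g.\]
By Proposition \ref{prop:closure} and the projection formula, the corresponding term of $\Int(g^\sharp)$ is
\[\big\langle R\pi_*\big(\mathcal O_{\mathcal S_{L_1}}\otimes^{\mathbb L}_{\mathcal O_{\N_m}}\mathcal O_{\mathcal S_{L_2}}\big)\big\rangle_g.\]
The maps $S_{L_j}\to(\N_m)_\eta$ are smooth. So the two terms differ by the contributions of vertical sheaves. Lemma \ref{lem:dimension} applies to these with $u=e_{r+1}$. The difference is therefore a sum over pairs of modular lattices with $e_1\in\Xi_1$, as in \eqref{eq:error}.

Its multiplicities do not change when $x\in U_r$ is applied to both $L_1$ and $\Xi_1$. By Lemma \ref{lem:negligible} (1), some $x$ fixes $\Xi_1$ and has $\psi_{e_{r+1}}(x)\neq1$. So the weighted sum of the multiplicities over $L_1$ vanishes. This proves the equality.

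For strongly regular $g$, the theorem now follows from \eqref{eq:Liu}, Proposition \ref{prop:FL}, Theorem \ref{thm:levelk} and Lemma \ref{lem:negligible} (1).

Finally, the maps to the space of invariants are open on the regular loci. So every regular matching pair is a limit of strongly regular ones. The orbital integrals are locally constant, and so is $\Int$ (cf.\ \cite{M}). Indeed, for elements near $g$, the bounds in the proof of Proposition \ref{prop:proper} place all intersections in one quasi-compact open. Elements sufficiently near $g$ act like $g$ on any given closed subscheme of that open. So they give the same intersection and the same graded sheaves in \eqref{eq:cone}. The identity therefore holds for all regular $g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} R. Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. \textbf{170} (2021).

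\bibitem{Ding} Z. Ding, \emph{A toy model of shtukas}, arXiv:1802.04482.

\bibitem{GHN} U. G\"ortz, X. He, S. Nie, \emph{Fully Hodge--Newton decomposable Shimura varieties}, Peking Math. J. \textbf{2} (2019).

\bibitem{Ill} L. Illusie, \emph{D\'eformations de groupes de Barsotti--Tate (d'apr\`es A. Grothendieck)}, Ast\'erisque \textbf{127} (1985).

\bibitem{J} H. Jacquet, \emph{Smooth transfer of Kloosterman integrals}, Duke Math. J. \textbf{120} (2003).

\bibitem{dJM} A. J. de Jong, W. Messing, \emph{Crystalline Dieudonn\'e theory over excellent schemes}, Bull. Soc. Math. France \textbf{127} (1999).

\bibitem{KR} S. Kudla, M. Rapoport, \emph{Special cycles on unitary Shimura varieties I. Unramified local theory}, Invent. Math. \textbf{184} (2011).

\bibitem{LZ} C. Li, W. Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem{Liu} Y. Liu, \emph{Relative trace formulae toward Bessel and Fourier--Jacobi periods on unitary groups}, Manuscripta Math. \textbf{145} (2014), arXiv:1012.4538.

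\bibitem{M} A. Mihatsch, \emph{Local constancy of intersection numbers}, Algebra Number Theory \textbf{16} (2022).

\bibitem{MZ} A. Mihatsch, W. Zhang, \emph{On the Arithmetic Fundamental Lemma conjecture over a general $p$-adic field}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem{RZ} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. \textbf{141}, Princeton University Press, 1996.

\bibitem{SW} P. Scholze, J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013).

\bibitem{SW2} P. Scholze, J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. \textbf{207}, Princeton University Press, 2020.

\bibitem{Tate} J. Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967.

\bibitem{VW} I. Vollaard, T. Wedhorn, \emph{The supersingular locus of the Shimura variety of $GU(1,n-1)$ II}, Invent. Math. \textbf{184} (2011).

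\bibitem{Z12} W. Zhang, \emph{On arithmetic fundamental lemmas}, Invent. Math. \textbf{188} (2012).

\bibitem{Z14} W. Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. (2) \textbf{180} (2014).

\bibitem{Z21} W. Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. (2) \textbf{193} (2021).

\bibitem{Z22} W. Zhang, \emph{More Arithmetic Fundamental Lemma conjectures: the case of Bessel subgroups}, arXiv:2108.02086.

\bibitem{ZZ1} Z. Zhang, \emph{Maximal parahoric arithmetic transfers, resolutions and modularity}, arXiv:2112.11994.

\bibitem{ZZ2} Z. Zhang, \emph{Non-reductive special cycles and twisted arithmetic fundamental lemma}, arXiv:2406.00986.

\end{thebibliography}
\end{document}
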